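\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\nt}[1]{\|#1\|_{\mathbb T}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[The threshold for the absolutely continuous spectrum]
{The threshold for the absolutely continuous spectrum of Schr\"odinger operators with slowly decaying Wigner--von Neumann potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Wigner--von Neumann potential $2\tau(x)\cos2\pi(\omega x+\delta)$ with an amplitude $\tau$ which decays slower than every power. It is added to the discrete Laplacian, to a periodic Schr\"odinger operator, or to a second oscillating term with the same amplitude. We find an explicit series, built from $\tau$ and the continued fraction of $\omega$, which determines the spectral type. If it converges, the absolutely continuous spectrum is preserved. If it diverges, the spectrum is purely singular (for the differential operators, under a non-degeneracy condition). For $\tau(x)\sim(\ln x)^{-\beta}$ the transition takes place at $\beta=\frac12$. Below this value, for almost every boundary condition, the essential spectrum is pure point for Diophantine frequencies and singular continuous for strongly Liouville ones.
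\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Wigner--von Neumann potential \cite{WvN} is the product of an oscillating factor and a decaying amplitude. Its effect on the continuous spectrum is usually confined to a few resonance, or critical, points, where the spectral density vanishes or an embedded eigenvalue appears. The slower the amplitude decays, the more such points there are and the deeper the zeroes become. In this paper we find the exact rate of decay at which the resonances destroy the absolutely continuous spectrum altogether.

Let
\begin{equation}\label{qWN}
q_{WN}(x):=2\tau(x)\cos2\pi(\omega x+\delta).
\end{equation}
We study three self-adjoint operators:
\begin{align*}
\mathcal L_\alpha u&:=-u''+\mu qu+q_{WN}u,\\
\mathcal M_\alpha u&:=-u''+\tau qu+q_{WN}u,\\
(\mathcal J_\alpha u)(x)&:=u(x+1)+u(x-1)+q_{WN}(x)u(x).
\end{align*}
The first two act in $L_2(\mathbb R_+)$ with the boundary condition $u(0)\cos\alpha=u'(0)\sin\alpha$. The third acts in $l_2(\{0,1,\dots\})$ with $u(-1)\cos\alpha=u(0)\sin\alpha$, $\alpha\neq\frac\pi2$. We assume that
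\begin{equation}\label{conditions}
\begin{array}{l}
\cdot\ q\text{ is real, bounded and $1$-periodic, and }\int_0^1q=0,\\
\cdot\ \omega>0\text{ is irrational},\ \mu,\delta\in\mathbb R,\ \alpha\in[0,\pi),\\
\cdot\ \tau\text{ is positive and non-increasing on }[0,\infty)\text{ and tends to zero}.
\end{array}
\end{equation}
Denote the spectral density by $\rho_\alpha'$ and the essential spectrum by $\Sigma$. For the three operators $\Sigma$ is, respectively, the union of the bands of the periodic operator, $[0,\infty)$ and $[-2,2]$.

For $\mathcal L_\alpha$ with $\tau(x)=cx^{-\gamma}$, $\gamma\in(\frac12,1]$, Kurasov and Naboko \cite{KN} found two critical points in every band. The zeroes of $\rho_\alpha'$ at these points, called pseudogaps, are of power type for $\gamma=1$; see Naboko and Simonov \cite{NS}, and \cite{S12} for $\mathcal J_\alpha$. For $\gamma<1$ Simonov \cite{S16} proved that they are exponential: generically $-\ln\rho'_\alpha(\lambda)\asymp|\lambda-\nu_{cr}|^{-(1-\gamma)/\gamma}$ near a critical point $\nu_{cr}$. For smaller $\gamma$ resonances of higher orders appear, but by results of Lukic and of Lukic and Ong the absolutely continuous spectrum survives.

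\begin{prop}[\cite{L11,L13,LO}]\label{prop Lukic}
Let \eqref{conditions} hold and $\tau\in L_p(\mathbb R_+)$ for some $p<\infty$. Then the absolutely continuous spectrum of $\mathcal L_\alpha$ and of $\mathcal J_\alpha$ is $\Sigma$. The same holds for $\mathcal M_\alpha$ if $q$ is a trigonometric polynomial.
\end{prop}

For rational $\omega$ no rate of decay is needed \cite{St91,St94}. For irrational $\omega$ we know of no earlier result, positive or negative, for these models beyond the $L_p$ classes. We consider amplitudes with a variable exponent:
\begin{equation}\label{gamma}
\tau(x)=x^{-\gamma(x)}\text{ for large }x,\text{ where }\gamma\text{ is non-increasing and tends to zero}.
\end{equation}
For large $l\in\mathbb N$ let $x_l$ be the first point of this range at which $\gamma(x_l)=\frac1l$. Put
\begin{equation}\label{series}
\tau_l:=\tau(x_l),\qquad d_l:=\min_{0<|j|\le l}\nt{j\omega},\qquad
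\mathfrak S:=\sum_l\min\{\tau_l^2,d_l\},
\end{equation}
where $\nt\cdot$ is the distance to the nearest integer.

If $q=0$, the differential operators have only one frequency and keep their absolutely continuous spectrum for every $\tau$ \cite{St91}. Some condition on $q$ is therefore needed for a converse result. Let $\widehat q(n)$ be the Fourier coefficients of $q$. We call $\mathcal L_\alpha$ and $\mathcal M_\alpha$ \emph{non-degenerate} in either of two cases:
\begin{itemize}
\item[(Q1)] $|\widehat q(n)|\ge n^{-Cn}$ for some $C$ and all large $n$;
\item[(Q2)] $q(x)=c\cos2\pi(x+x_0)$, $c\neq0$, and $\omega$ lies outside the set of measure zero given by Lemma \ref{lem paths}.
\end{itemize}
For instance, (Q1) holds for the sawtooth function and for $e^{\cos2\pi x}$ minus its mean. The operator $\mathcal J_\alpha$ is always called non-degenerate. Our main result is the following.

\begin{thm}\label{thm main}
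Let \eqref{conditions} and \eqref{gamma} hold. Consider any of the operators $\mathcal L_\alpha$, $\mathcal M_\alpha$, $\mathcal J_\alpha$.
\\1. If $\mathfrak S<\infty$, then for a.e. $\lambda\in\Sigma$ all solutions of the eigenfunction equation are bounded and $\rho_\alpha'(\lambda)>0$.
\\2. If $\mathfrak S=\infty$ and the operator is non-degenerate, then it has no absolutely continuous spectrum for any $\alpha$. In the case of $\mathcal L_\alpha$ this holds for a.e. $\mu$.
\end{thm}

For the discrete operator the criterion is thus necessary and sufficient at every irrational frequency and every phase. By the Kato--Birman theorem, adding a summable potential does not change the conclusions about the absolutely continuous spectrum.

For logarithmic amplitudes we also determine the type of the singular spectrum. Let $Q_k$ be the denominators of the convergents of $\omega$.

\begin{thm}\label{thm log}
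Let \eqref{conditions} hold with $\tau(x)=c\ln^{-\beta}(x+2)$, $c,\beta>0$.
\\1. If $\beta>\frac12$, then $\mathfrak S<\infty$, and if $\beta<\frac12$, then $\mathfrak S=\infty$. For $\beta=\frac12$ one has $\mathfrak S=\infty$ if $\sum\frac1{\ln Q_k}=\infty$, which is true for a.e. $\omega$, and $\mathfrak S<\infty$ if $\sum\frac{\ln\ln Q_k}{\ln Q_k}<\infty$.

Let further $\beta<\frac12$ and let the operator be non-degenerate. Then the following holds for a.e. $\alpha$ (for a.e. pair $(\mu,\alpha)$ in the case of $\mathcal L_\alpha$).
\\2. If $Q_{k+1}\le Q_k^C$ for some $C$ and all large $k$, then the spectrum is pure point. The eigenvalues are dense in $\Sigma$, and the corresponding eigenfunctions decay faster than every power.
\\3. If $\ln Q_{k+1}\ge Q_k^{3/\beta}$ for infinitely many $k$, then the spectrum is purely singular continuous on $\Sigma$.
\end{thm}

For example, for a.e. $\omega$ and a.e. boundary condition the operator
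\begin{equation*}
-\frac{d^2}{dx^2}+\frac{\cos2\pi x+\cos2\pi\omega x}{\ln^{\beta}(x+2)}
\end{equation*}
has absolutely continuous spectrum $[0,\infty)$ for $\beta>\frac12$, none for $\beta=\frac12$, and dense pure point spectrum for $\beta<\frac12$. The critical exponent grows with the number of frequencies, so no power of the logarithm can replace the $L_p$ condition for all finite sums of Wigner--von Neumann terms.

\begin{thm}\label{thm several}
In $\mathcal L_\alpha$ or $\mathcal M_\alpha$ take $\tau(x)=c\ln^{-\beta}(x+2)$ and replace \eqref{qWN} by $2\tau(x)\sum_{i=1}^rc_i\cos2\pi(\omega_ix+\delta_i)$, where $c_i,\omega_i>0$ and $1,\omega_1,\dots,\omega_r$ are rationally independent. If $\beta>\frac r2$, the conclusion of item 1 of Theorem \ref{thm main} holds. If $0<\beta<\frac r2$ and \textup{(Q1)} holds, then for a.e. $(\omega_1,\dots,\omega_r)$ the conclusion of item 2 of Theorem \ref{thm log} holds.
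\end{thm}

The series \eqref{series} has a simple meaning. Freeze the amplitude at a small value $s$. The resulting quasi-periodic operator has a gap of width roughly $s^l$ at a distance of order $s^2$ from each critical point of order $l$. The gaps of the first order, which govern the asymptotics in \cite{S16}, are wider than their displacement. The gaps of high order are much narrower, and they move across the spectrum as $x$ grows. Such a gap acts as a barrier once $x\tau(x)^l\gg1$, that is, for $x>x_l$, and from then on it sweeps an interval of length about $\tau_l^2$. By a theorem of Fuchs and Kim \cite{FK}, almost every point lies in infinitely many of these intervals exactly when $\mathfrak S=\infty$.

The main difficulty is to prove that the gaps are not too narrow. For the sum of two cosines the leading coefficient of the width is a sum over lattice paths with terms of both signs. We bound it from below by analytic continuation to the bottom of the spectrum, where there is no cancellation. We do not know whether item 2 of Theorem \ref{thm main} holds for every non-constant $q$. We also do not study the embedded singular spectrum in the case $\mathfrak S<\infty$.

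Decaying potentials with pure point spectrum were known in the random case \cite{KU} and from special deterministic constructions \cite{R}. The closest earlier result on the singular side is due to Last \cite{Last}, who showed that a decaying perturbation of bounded variation can destroy the absolutely continuous spectrum of a suitable background. Our normal forms are of the kind used in reducibility theory \cite{MP,E}, and removing all non-resonant terms in a single step is an idea of Hou and You \cite{HY}. Expansions of gap widths in the coupling go back to Levy and Keller \cite{LK}. Localisation is deduced from barriers by a Borel--Cantelli argument in the spirit of Kirsch, Molchanov and Pastur \cite{KMP}.

The paper is organised as follows. Section \ref{sec prelim} collects auxiliary facts. In Section \ref{sec reduction} we reduce the equation with frozen amplitude to a model problem, which is brought to normal form in Section \ref{sec model}. Section \ref{sec elliptic} treats solutions away from resonances. In Section \ref{sec width} we estimate the width of a resonance, and in Section \ref{sec hyperbolic} the growth of solutions which pass through it. The theorems are proved in Section \ref{sec proof}.

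We write $e(\theta):=e^{2\pi i\theta}$ and $\Lambda(z):=\diag(e^{i\pi z},e^{-i\pi z})$. In the proofs the letters $c,C$ denote positive constants which may change from line to line.

\section{Preliminaries}\label{sec prelim}

For large $x<x'$ the inequality $\gamma(x')\le\gamma(x)\le1$ gives $\tau(x')\ge\tau(x)x/x'$, and so
\begin{equation}\label{slow}
0\le\tau(x)-\tau(x')\le\tau(x)\frac{x'-x}{x'}.
\end{equation}
In particular, $\gamma$ is continuous, $x_l$ is well defined, and $\tau_l$ tends to zero monotonically. For large $x$ and $l$,
\begin{equation}\label{tau l}
\tau(x)<\tau_l\ \Rightarrow\ x\ge\tau(x)^{-l},\qquad
\tau(x)>\tau_l\ \Rightarrow\ x\le\tau(x)^{-l}.
\end{equation}
For $Q_k\le l<Q_{k+1}$ one has
\begin{equation}\label{cf}
\frac1{2Q_{k+1}}<d_l=\nt{Q_k\omega}<\frac1{Q_{k+1}}<\frac1l.
\end{equation}

\begin{prop}[\cite{FK}]\label{prop FK}
Let $\psi(l)>0$ be non-increasing. The set of $y$ such that $\nt{y+l\omega}<\psi(l)$ for infinitely many $l\in\mathbb N$ has full measure if and only if $\sum\min\{\psi(l),d_l\}=\infty$.
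\end{prop}

This set is mapped into itself by $y\mapsto y+\omega$. Hence, by ergodicity, it has measure zero if the series converges.

\begin{prop}[Cartan's estimate, {\cite[Lecture 11]{Levin}}]\label{prop Cartan}
Let $f$ be analytic in $|z-z_0|\le6R$, with $f(z_0)=1$ and $|f|\le e^H$, and let $\varepsilon\in(0,1)$. Then $|f|\ge(\varepsilon/2)^{CH}$ in $|z-z_0|\le R$ outside discs with the sum of radii at most $\varepsilon R$. The constant $C$ is absolute.
\end{prop}

\begin{lem}\label{lem mean}
Let $D\subset\mathbb C$ be a bounded simply connected domain, $\mathcal K\subset D$ a compact set and $\Gamma\subset D$ a closed segment. There exists $C$ such that for every $f$ analytic in $D$ with $|f|\le1$ and every $z\in\mathcal K$
\begin{equation*}
\int_\Gamma\ln\frac1{|f|}\le C\ln\frac1{|f(z)|}.
\end{equation*}
\end{lem}

\begin{proof}
Map $D$ onto the unit disc and factor $f$ into a Blaschke product and a function without zeroes. For the latter use Harnack's inequality. For a Blaschke factor with the zero $a$ the integral is at most $C(1-|a|)$, while the logarithm on the right is at least $c(1-|a|)$.
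\end{proof}

For a solution $u$ of the eigenfunction equation let $\vec u(n):=(u(n),u'(n))^T$, and in the discrete case $\vec u(n):=(u(n),u(n-1))^T$. The transfer matrices are defined by $\vec u(n)=T(n,m)\vec u(m)$, and $T(n):=T(n,0)$. They have determinant one. We use three standard facts about bounded potentials.
\begin{itemize}
\item[(a)] One has $\rho_\alpha'(\lambda)>0$ for a.e. $\lambda$ at which all solutions are bounded \cite{Sim96}.
\item[(b)] A set of Lebesgue measure zero has zero spectral measure for a.e. $\alpha$ \cite[Chapter 11]{SimTI}.
\item[(c)] For a.e. $\lambda$ with respect to the spectral measure, the solution which satisfies the boundary condition is polynomially bounded \cite{Sim82}.
\end{itemize}

\begin{lem}\label{lem Green}
For a.e. $\lambda\in\mathbb R$ there exist a non-zero solution $\chi$ and a constant $C$ with the following properties.
\\1. If $\rho_\alpha'(\lambda)>0$, then $\|T(n)\|\le Cn^3$ for all $n\ge1$.
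\\2. If $n\ge C$ and $\|T(n)\|\ge\exp(n^{1/3})$, then $\|\vec\chi(m)\|\le Cm^3\exp(-n^{1/3})$ for all $m>n$.
\end{lem}

\begin{proof}
Let $\varphi$ be a real solution satisfying the boundary condition. For a.e. $\lambda$ the Weyl function has a finite boundary value. Then the Green's function at $\lambda+i0$ equals $\varphi(x)\chi(x')$ for $x\le x'$, where $\chi$ is a solution independent of $\varphi$.

Restrict $\lambda$ to a bounded interval. Let $f_{n,1},f_{n,2}$ be the indicators of $[n,n+\varepsilon]$ and $[n+\varepsilon,n+2\varepsilon]$, or in the discrete case of $\{n\}$ and $\{n-1\}$. For small fixed $\varepsilon$, Taylor's formula gives $\|\vec u(n)\|\le C\max_i|(u,f_{n,i})|$ for every solution $u$.

For $1\le n<m$ the product $(\varphi,f_{n,i})(\chi,f_{m,i'})$ is the boundary value of a matrix element of the resolvent. This is the Cauchy transform of a measure with variation at most one. By Kolmogorov's weak type inequality, it exceeds $m^3$ in modulus on a set of measure at most $Cm^{-3}$. The Borel--Cantelli lemma yields, for a.e. $\lambda$,
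\begin{equation}\label{Green}
\|\vec\varphi(n)\|\,\|\vec\chi(m)\|\le Cm^3,\qquad1\le n<m.
\end{equation}
In particular, $\|\vec\chi(m)\|\le Cm^3$. If $\rho_\alpha'(\lambda)>0$, then $\chi$ and $\overline\chi$ are independent, which proves item 1. In item 2 we must have $\|\vec\varphi(n)\|\ge c\exp(n^{1/3})$, and \eqref{Green} gives the result.
\end{proof}

\section{Reduction to the model problem}\label{sec reduction}

In the eigenfunction equation replace $\tau(x)$ by a constant $s\in\mathbb C$ and $\delta$ by $\theta$. We call the result the \emph{frozen equation} and denote its transfer matrix from $0$ to $1$ by $A(\lambda,\mu;s,\theta)$. For $\mathcal M_\alpha$ and $\mathcal J_\alpha$ nothing depends on $\mu$, but we keep this parameter in order to treat the three cases together. Locally uniformly in the parameters,
\begin{equation}\label{freeze}
T(n+1,n)=A(\lambda,\mu;s,\theta_n)+O\Bigl(\sup_{[n,n+1]}|\tau-s|\Bigr),\qquad\theta_n:=\delta+n\omega.
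\end{equation}

We parametrise $\Sigma$, up to a countable set, by $y\in(\nu,\nu+1)$, $\nu=0,1,\dots$. For $\mathcal L_\alpha$ let $\lambda(y,\mu)$ be the point of the spectrum of the periodic operator with the quasi-momentum $\pi y$. For $\mathcal M_\alpha$ let $\lambda=(\pi y)^2$. For $\mathcal J_\alpha$ let $\lambda=2\cos\pi y$ and $\nu=0$. In all cases $\lambda$ is real analytic and $\partial_y\lambda\neq0$. At $s=0$ the matrix $A$ has the eigenvalues $e^{\pm i\pi y}$. Let $B_0(y,\mu)$ be the matrix of the eigenvectors with the first components equal to one. Then
\begin{equation*}
\mathcal A(y,\mu;s,\theta):=B_0^{-1}A(\lambda(y,\mu),\mu;s,\theta)B_0=\Lambda(y)+O(s).
\end{equation*}

For $t\in(0,1)$ let $\mathcal B_t$ be the Banach algebra of series
\begin{equation*}
F=\sum_{m\ge0}\sum_{|j|\le m}F_{mj}s^me(j\theta),\qquad\|F\|_t:=\sum|F_{mj}|(2t)^mt^{-|j|/2}<\infty.
\end{equation*}
We call $j$ the \emph{mode}. For matrices we add the norms of the entries. The expansion of solutions in powers of the potential shows that the entries of $\mathcal A$ belong to $\mathcal B_t$. For $|s|\le2t$ and real $\theta$ one has $|F|\le\|F\|_t$, and
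\begin{equation}\label{tail}
|F|\le t^{K/2}\|F\|_t\quad\text{if $F$ contains only modes }|j|>K.
\end{equation}
Furthermore,
\begin{equation}\label{order}
\|F\|_t\le(t/t_0)^{m/2}\|F\|_{t_0}\quad\text{if }F=O(s^m)\text{ and }t\le t_0.
\end{equation}

We call a matrix series \emph{symmetric} if it has the form $\left(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\right)$ for real values of all variables and parameters. The matrix $\mathcal A$ is symmetric. Put
\begin{equation*}
(\sigma F)(s,\theta):=F(s,\theta+\omega),\qquad\mathcal D_zY:=Y-\Lambda(z)^{-1}(\sigma Y)\Lambda(z).
\end{equation*}
The operator $\mathcal D_z$ preserves symmetry. It multiplies the mode $j$ of the diagonal, lower-left and upper-right entries, respectively, by
\begin{equation}\label{divisors}
1-e(j\omega),\qquad1-e(j\omega+z),\qquad1-e(j\omega-z).
\end{equation}

Fix an integer $p\ge2$, a number $\mu_0>0$ and a closed interval $I\subset(\nu,\nu+1)$ such that
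\begin{equation}\label{I}
y+j\omega\notin\mathbb Z\quad\text{for }y\in I,\ |j|\le8p.
\end{equation}
The constants below may depend on these data.

\begin{lem}\label{lem Birkhoff}
There exist $t_0>0$, open rectangles $U\supset I$ and $D\supset[-\mu_0,\mu_0]$ in $\mathbb C$, and bounded analytic functions $B,F,\eta$ of $(z,\mu)\in U\times D$ with entries in $\mathcal B_{t_0}$, such that
\begin{equation}\label{model}
(\sigma B)^{-1}\mathcal A(\eta,\mu)B=\Lambda(z)e^{F}.
\end{equation}
The matrices $B=\mathrm{Id}+O(s)$ and $F=O(s^{8p+1})$ are symmetric, and $F$ is traceless. The scalar series
\begin{equation*}
\eta=z+v(z,\mu)s^2+O(s^3)
\end{equation*}
does not depend on $\theta$ and is real for real arguments.
\end{lem}

\begin{proof}
Start with $B=\mathrm{Id}$, $\eta=z$ and $F=O(s)$. Suppose that \eqref{model} holds with $F=F_ms^m+O(s^{m+1})$, $m\le8p$. The diagonal part of the zero mode of $F_m$ has the form $i\pi a\diag(1,-1)$, where $a=a(z,\mu)$ is real for real arguments. By \eqref{divisors} and \eqref{I}, the rest of $F_ms^m$ equals $-\mathcal D_zY$ with a symmetric traceless $Y=O(s^m)$. Replacing $B$ by $Be^Y$ turns the right-hand side of \eqref{model} into $\Lambda(z+as^m)e^{O(s^{m+1})}$. Now substitute $z-as^m$ for $z$. This gives \eqref{model} with $F=O(s^{m+1})$, after $t_0$, $U$ and $D$ are decreased. For $m=1$ the number $a$ is zero for $\mathcal L_\alpha$ and $\mathcal J_\alpha$, and is proportional to $\int_0^1q=0$ for $\mathcal M_\alpha$. Hence $\eta$ has no linear term.
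\end{proof}

\section{The model problem}\label{sec model}

We now remove from \eqref{model} all non-resonant modes up to an order $K$. It is essential that the constants do not depend on $K$. We denote by $y_l$ the point of $I$, if there is one, such that $y_l+l\omega\in\mathbb Z$.

\begin{lem}\label{lem normal}
There exist $M_0$ and $C$ such that the following holds for all sufficiently small $t$ and all $K\in\mathbb N$.
\\1. Let $y\in I$, $\mu\in[-\mu_0,\mu_0]$ and $\nt{y+j\omega}\ge M_0t^2$ for $|j|\le K$. Then
\begin{equation}\label{normal 1}
(\sigma\widetilde B)^{-1}\mathcal A(y,\mu)\widetilde B=\Lambda(z(s))e^{Z_0+Z_1},
\end{equation}
where $z(s)$ is real for real $s$ and $Z_0$ is diagonal.
\\2. Let $1\le l\le K$, $y_l\in I$ and $d_{2K}\ge t^p$. Then
\begin{equation}\label{normal 2}
(\sigma\widetilde B)^{-1}\mathcal A(\widetilde y,\mu)\widetilde B=\Lambda(y_l)e^{Z_0+Z_1},\qquad
Z_0=\begin{pmatrix}0&\widetilde g\,e(-l\theta)\\g\,e(l\theta)&0\end{pmatrix}.
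\end{equation}
All terms are analytic in $\mu\in D$, and $g,\widetilde g,\widetilde y$ depend only on $(s,\mu)$. The function $\widetilde y$ is real for real arguments, $\widetilde y(0,\mu)=y_l$, and
\begin{equation}\label{tongue}
|\widetilde y(s,\mu)-y_l-v(y_l,\mu)s^2|\le Ct^3,\qquad|s|\le2t.
\end{equation}

In both cases $\widetilde B,Z_0,Z_1$ are symmetric and have entries in $\mathcal B_t$. The matrices $Z_0,Z_1$ are traceless, $\|Z_0\|_t,\|Z_1\|_t\le t$, and $Z_1$ contains only modes $|j|>K$. At $s=0$ one has $Z_0=Z_1=0$ and $\widetilde B=\mathrm{Id}$. For $|s|\le2t$ and real $\theta$ one has $\|\widetilde B-\mathrm{Id}\|\le Ct$.
\end{lem}

\begin{proof}
In case 1 let $z=z(s)$ be the solution of $\eta(z,\mu;s)=y$ given by the implicit function theorem; then $\|z-y\|_t\le Ct^2$. In case 2 let $z=y_l$. We look for $\widetilde B=B(z+\xi)e^Y$, where $Y$ is traceless and $\xi$ is a series in $s$ alone. In case 1 we take $\xi=0$, and in case 2 we put $\widetilde y=\eta(z+\xi)$. Let $\Xi:=i\pi\xi\diag(1,-1)$. By \eqref{model}, the left-hand side of \eqref{normal 1} or \eqref{normal 2} equals $\Lambda(z)e^Z$, where
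\begin{equation*}
Z=\ln\bigl(e^{-\Lambda(z)^{-1}(\sigma Y)\Lambda(z)}e^{\Xi}e^{F(z+\xi)}e^Y\bigr)=:\mathcal D_zY+\Xi+\mathcal N(Y,\Xi).
\end{equation*}
Here $\mathcal N$ is the sum of $F(z+\xi)$ and of terms at least quadratic in the four exponents. By \eqref{order}, $\|F\|_t\le t^{4p}$ on $U\times D$ for small $t$. Hence on the ball $\|Y\|_t+\|\Xi\|_t\le t^{2p}$ the map $\mathcal N$ is bounded by $Ct^{4p}$ and has Lipschitz constant at most $Ct^{2p}$.

Define projections $\Pi$ and $\Pi_0$ on traceless matrices. In case 1 let $\Pi_0=0$ and let $\Pi$ keep the modes $|j|\le K$ of the off-diagonal entries. For these modes $|1-e(j\omega\pm y)|\ge4M_0t^2$, while $\|e(\pm z)-e(\pm y)\|_t\le Ct^2$. So for large $M_0$ the elements $1-e(j\omega\pm z)$ have inverses in $\mathcal B_t$ of norm at most $t^{-2}$.

In case 2 let $\Pi_0$ keep the zero mode of the diagonal. Let $\Pi$ keep all other modes $|j|\le K$, except the two which occur in $Z_0$ in \eqref{normal 2}. For the modes kept by $\Pi$ the numbers \eqref{divisors} have the form $1-e(j'\omega)$ with $0<|j'|\le2K$, so their moduli are at least $t^p$.

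In both cases $\|\mathcal D_z^{-1}\Pi\|\le t^{-p}$. Therefore for small $t$ the map
\begin{equation*}
(Y,\Xi)\mapsto(-\mathcal D_z^{-1}\Pi\mathcal N,\,-\Pi_0\mathcal N)
\end{equation*}
is a contraction of the ball. At its fixed point $Z=(1-\Pi-\Pi_0)\mathcal N$, which has the required form and size. The iterations preserve symmetry, analyticity in $\mu$ and vanishing at $s=0$. The estimates of $\widetilde y$ and $\widetilde B$ follow from $\|\xi\|_t,\|Y\|_t\le t^4$.
\end{proof}

Since $y_l+l\omega\in\mathbb Z$, in case 2 one has
\begin{equation}\label{covariance}
\sigma Z_0=\Lambda(y_l)Z_0\Lambda(y_l)^{-1}.
\end{equation}

\section{Away from resonances: elliptic case}\label{sec elliptic}

In this section $p=2$.

\begin{lem}\label{lem level}
Under the conditions of item 1 of Lemma \ref{lem normal}, let $\tau(n')\le t$ and $n'\le n''\le t^{1-K/2}$. Then
\begin{equation*}
\|B_0^{-1}T(n'',n')B_0\|\le1+Ct.
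\end{equation*}
\end{lem}

\begin{proof}
Put $W_n:=\widetilde B(\tau(n),\theta_n)=\mathrm{Id}+O(t)$. By Cauchy's estimate $\|\partial_s\widetilde B\|\le C$ for $|s|\le t$. For real $s$ and $\theta$ the matrix $\Lambda(z)e^{Z_0}$ is unitary. By \eqref{freeze}, \eqref{tail} and \eqref{normal 1},
\begin{equation*}
\|W_{n+1}^{-1}B_0^{-1}T(n+1,n)B_0W_n\|\le1+Ct^{K/2}+C(\tau(n)-\tau(n+1)).
\end{equation*}
It remains to multiply these inequalities over $n'\le n<n''$.
\end{proof}

Let $n_m$ be the smallest integer with $\tau(n_m)\le2^{-m}$.

\begin{lem}\label{lem bounded}
Let $y+j\omega\notin\mathbb Z$ for all $j$. Suppose that for every $M$ the inequality
\begin{equation}\label{nonres}
\nt{y+j\omega}\ge M\tau^2_{\lceil|j|/10\rceil}
\end{equation}
holds for all but finitely many $j$. Then for every $\mu\in\mathbb R$ all solutions at $\lambda=\lambda(y,\mu)$ are bounded.
\end{lem}

\begin{proof}
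Choose $I\ni y$ satisfying \eqref{I}. Let $t=2^{-m}$ be small and let $l$ be the largest index with $\tau_l\ge t/4$. By \eqref{slow}, $\tau(n_{m+1})>t/4>\tau_{l+1}$. So \eqref{tau l} gives
\begin{equation*}
n_{m+1}\le(4/t)^{l+1}\le t^{1-5l}.
\end{equation*}
Take $K=10l$. By \eqref{nonres} with $M=16M_0$ we have $\nt{y+j\omega}\ge M_0t^2$ for $|j|\le K$; for the finitely many exceptional $j$ this is true because $t$ is small. Lemma \ref{lem level} gives $\|B_0^{-1}T(n,n_m)B_0\|\le1+C2^{-m}$ for $n_m\le n\le n_{m+1}$. The product of these bounds converges.
\end{proof}

\section{Position and width of a resonance}\label{sec width}

In this section we prove that the resonance \eqref{tongue} moves when $s$ changes, and that its width $|g|$ is not too small for most values of $(s,\mu)$.

\subsection{The lattice of frequencies}
Fix $y$ and put $k:=\pi y$. Let $\mathcal H$ be the space of functions $f(x,\theta)$ which are trigonometric polynomials in $\theta$, are locally square summable in $x$, and satisfy
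\begin{equation*}
f(x+1,\theta)=e^{ik}f(x,\theta+\omega).
\end{equation*}
With the scalar product of $L_2([0,1]^2)$ it has the orthonormal basis
\begin{equation*}
\phi_{h,j}:=e^{ikx}e((j\omega-h)x+j\theta),\qquad(h,j)\in\mathbb Z^2.
\end{equation*}
Let $H_0:=-\frac{d^2}{dx^2}$ and $\lambda_0:=k^2$. Then $(H_0-\lambda_0)\phi_{h,j}=\Delta_{h,j}\phi_{h,j}$, where
\begin{equation}\label{Delta}
\Delta_{h,j}=4\pi^2(j\omega-h)(j\omega-h+y).
\end{equation}
Multiplication by $V:=q(x)+2\cos2\pi(\omega x+\theta)$ acts on the lattice by steps. The steps $j\to j\pm1$ have weight one, and the step $h\to h+h'$ has weight $\widehat q(-h')$.

In the discrete case $x$ is an integer, the index $h$ and the term $q$ are absent, and $H_0$ is the free difference expression. Then $\lambda_0=2\cos k$ and $\Delta_j=2\cos(k+2\pi j\omega)-2\cos k$.

Let $P$ be the projection onto the kernel of $H_0-\lambda_0$, and $G:=(H_0-\lambda_0)^{-1}(1-P)$. The operator $G$ is bounded on each mode $j$, so it acts in $\mathcal H$.

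\begin{lem}\label{lem twist}
The function $v(\cdot,0)$ does not vanish identically on $I$.
\end{lem}

\begin{proof}
Let $\mu=0$; for $\mathcal L_\alpha$ this amounts to replacing $q$ by zero. Take $z=y\in I$ with $y+j\omega\notin\mathbb Z$ for all $j$, so that $P$ projects onto $\phi_{0,0}$. Consider the frozen equation at
\begin{equation*}
\lambda(\eta,0)=\lambda_0+\lambda_2s^2+O(s^3),\qquad\lambda_2=v\,\partial_y\lambda.
\end{equation*}
By \eqref{model}, its solution whose initial vector is the first column of $B_0(\eta)B$ has the form $\phi_{0,0}+sf_1+s^2f_2+O(s^3)$ with $f_1,f_2\in\mathcal H$. The terms of order $s$ give $(1-P)f_1=-GV\phi_{0,0}$. The terms of order $s^2$ then give
\begin{equation*}
\lambda_2=(Vf_1,\phi_{0,0})=-\frac1{\Delta_{0,1}}-\frac1{\Delta_{0,-1}}-\sum_{h\neq0}\frac{|\widehat q(h)|^2}{\Delta_{h,0}}.
\end{equation*}
This is a meromorphic function of $y\in\mathbb C$. It has a pole at $y=\omega$, where only the second denominator vanishes.
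\end{proof}

\subsection{The leading coefficient}
Now let $y=y_l$ and $n:=y_l+l\omega\in\mathbb N$. Then $\Delta$ vanishes at exactly two sites, $\mathbf 0=(0,0)$ and $\mathbf 1=(n,l)$. Let $N$ be the least number of steps with non-zero weights which lead from $\mathbf 0$ to $\mathbf 1$. For large $l$ it equals $l$ in the discrete case, $l+1$ in the case (Q1), and $l+n$ in the case (Q2). In particular, $N\le(\omega+2)l$. Put
\begin{equation}\label{a l}
a_l:=\sum\frac{\text{product of the weights of the steps}}{\text{product of $\Delta$ over the intermediate vertices}},
\end{equation}
where the sum is over all paths from $\mathbf 0$ to $\mathbf 1$ with $N$ steps.

\begin{lem}\label{lem leading}
In item 2 of Lemma \ref{lem normal} let $K\ge N$. Then $g(s,s)=g_Ns^N+O(s^{N+1})$ with $|g_N|\ge c|a_l|$.
\end{lem}

\begin{proof}
For $\mu=s$ the frozen equation is $(H_0+sV)u=\lambda u$ in all three cases. Take $\lambda=\lambda(\widetilde y(s,s),s)$. We work with power series in $s$ modulo $s^{K+1}$, so that $Z_1=0$. Let $\Psi(x,\theta)$ be the row of two solutions whose initial vectors are the columns of $B_0\widetilde B$. By \eqref{normal 2},
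\begin{equation*}
\Psi(x+1,\theta)=\Psi(x,\theta+\omega)\Lambda(y_l)e^{Z_0(\theta)}.
\end{equation*}
Put $(f,\widetilde f):=\Psi e^{-xZ_0}$. By \eqref{covariance} this row satisfies the same relation without the factor $e^{Z_0}$. Hence the coefficients of $f$ and of $e(l\theta)\widetilde f$ belong to $\mathcal H$. At $s=0$ these two functions equal $\phi_{\mathbf 0}$ and $\phi_{\mathbf 1}$. Substituting $\Psi=(f,\widetilde f)e^{xZ_0}$ into the equation we get
\begin{equation}\label{inhom}
(H_0-\lambda_0+\mathcal U)f=gw,\qquad\mathcal U:=sV+\lambda_0-\lambda=O(s).
\end{equation}
Here $w=2e(l\theta)\partial_x\widetilde f+\widetilde gf$. In the discrete case $w=e(l\theta)(\widetilde f(x-1)-\widetilde f(x+1))+O(s)$, because the first columns of $e^{\pm Z_0}-\mathrm{Id}$ are divisible by $g$. Thus $w=w_1\phi_{\mathbf 1}+O(s)$, where $w_1=-2ik$ or $w_1=2i\sin k$, respectively.

From \eqref{inhom}, $f=(1+G\mathcal U)^{-1}(Pf+gGw)$ and $P\mathcal Uf=gPw$. Therefore
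\begin{equation*}
SPf=g\,(w_1\phi_{\mathbf 1}+O(s)),\qquad S:=\sum_{m\ge0}(-1)^mP\mathcal U(G\mathcal U)^mP.
\end{equation*}
The reflection $(h,j)\mapsto(n-h,l-j)$ preserves $\Delta$ and transposes the matrix of $V$. Hence the diagonal entries $S_{00}$ and $S_{11}$ of the $2\times2$ matrix $S$ are equal. By the definition of $N$,
\begin{equation*}
S_{10}=(-1)^{N-1}a_ls^N+O(s^{N+1}),\qquad S_{01}=O(s^N).
\end{equation*}
Write $Pf=f_0\phi_{\mathbf 0}+f_1\phi_{\mathbf 1}$, where $f_0=1+O(s)$ and $f_1=O(s)$. Eliminating $S_{00}=S_{11}$ from the two equations we obtain
\begin{equation*}
S_{10}f_0^2-S_{01}f_1^2=g\,(w_1+O(s)).
\end{equation*}
So $g$ has the stated form, with $|g_N|=|a_l/w_1|$.
\end{proof}

\subsection{The sum over paths for two cosines}
For $n,l\in\mathbb N$ and $y\in\mathbb C$ put
\begin{equation*}
D_{h,j}(y):=(m-jy)(m+(l-j)y),\qquad m=m(h,j):=jn-hl,
\end{equation*}
and
\begin{equation*}
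\Theta_{n,l}(y):=\sum_\Gamma\prod_{(h,j)\in\Gamma}\frac1{D_{h,j}(y)}.
\end{equation*}
The sum is over the paths from $(0,0)$ to $(n,l)$ with the steps $(1,0)$ and $(0,1)$, and $\Gamma$ is the set of intermediate vertices of a path. For $y=n-l\omega$ formula \eqref{Delta} reads $\Delta_{h,j}=4\pi^2l^{-2}D_{h,j}(y)$.

\begin{lem}\label{lem paths}
For a.e. $\omega>0$ and every $R$ there exists $C$ such that
\begin{equation*}
|\Theta_{n,l}(n-l\omega)|\ge l^{-Cl}
\end{equation*}
for all but finitely many pairs $(n,l)$ with $|n-l\omega|\le R$.
\end{lem}

\begin{proof}
It suffices to consider $R\in\mathbb N$, $\omega<R$ and $n\le2Rl$. Constants will depend on $R$. Fix a pair with large $l$ and with $b:=\gcd(n,l)\le l^{3/4}$. In the rectangle $[0,n]\times[0,l]$ the integer $m$ is a multiple of $b$ and takes each value at most $b+1$ times.

\emph{A point without cancellation.} Let $y_0:=il^{-3}$. If $m\neq0$, then $D_{h,j}(y_0)=m^2(1+O(l^{-2}))$. If $m=0$ at an intermediate vertex, then $0<j<l$ and $D_{h,j}(y_0)=j(l-j)l^{-6}>0$. A path has $O(l)$ vertices, so every term of $\Theta_{n,l}(y_0)$ has argument $O(1/l)$. Hence
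\begin{equation}\label{positive}
|\Theta_{n,l}(y_0)|\ge\frac12\sum_\Gamma\prod_\Gamma|D_{h,j}(y_0)|^{-1}\ge l^{-Cl}.
\end{equation}

\emph{Removal of the poles.} Let $|y|\le10R$ and $\varrho_{h,j}:=D_{h,j}(y)/D_{h,j}(y_0)$. Denote by $\mathcal E$ the set of vertices of the rectangle, other than $(0,0)$ and $(n,l)$, with $|m|\le20Rl$. At intermediate vertices outside $\mathcal E$ one has $|\varrho|\ge\frac15$. On $\mathcal E$ one has $|\varrho|\le(60Rl/|m|)^2$ if $m\neq0$, and $|\varrho|\le(10Rl^3)^2$ if $m=0$. By Stirling's formula,
\begin{equation}\label{poles}
\sum_{\mathcal E}\ln^+|\varrho|\le Cb\ln l+Cb\sum_{1\le m'\le20Rl/b}\ln\frac{60Rl}{bm'}\le Cl.
\end{equation}
Consider
\begin{equation*}
f(y):=\frac{\Theta_{n,l}(y)}{\Theta_{n,l}(y_0)}\prod_{\mathcal E}\varrho
=\frac1{\Theta_{n,l}(y_0)}\sum_\Gamma\prod_\Gamma\frac1{D_{h,j}(y_0)}\prod_{\Gamma\setminus\mathcal E}\frac1\varrho\prod_{\mathcal E\setminus\Gamma}\varrho.
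\end{equation*}
This function is analytic in $|y|\le10R$, and $f(y_0)=1$. By \eqref{positive} and \eqref{poles}, $|f|\le e^{Cl}$. Proposition \ref{prop Cartan}, with the radius $\frac32R$ and $\varepsilon=l^{-2}$, gives $|f|\ge l^{-Cl}$ on $[-R,R]$ outside a set of measure $Cl^{-2}$. Outside the same set $|\Theta_{n,l}|\ge l^{-Cl}$, again by \eqref{positive} and \eqref{poles}.

\emph{Choice of the frequency.} The exceptional values of $\omega=(n-y)/l$ have measure at most $Cl^{-3}$. This is summable over the pairs with $n\le2Rl$, so a.e. $\omega$ is exceptional only finitely many times. It remains to justify the restriction on $b$. For a.e. $\omega$ one has $|\omega-n/l|\ge c(l/b)^{-3}$ for all pairs. Together with $|\omega-n/l|\le R/l$ this gives $b\le Cl^{2/3}\le l^{3/4}$ for large $l$.
\end{proof}

\subsection{The estimate of the width}

\begin{lem}\label{lem width}
Let the operator be non-degenerate. In item 2 of Lemma \ref{lem normal} let $l$ be sufficiently large and $K\ge(\omega+2)l$. Then, with $C$ independent of $t$, $l$ and $K$,
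\begin{equation*}
\frac1t\int_{t/2}^t\int_{-\mu_0}^{\mu_0}\ln\frac1{|g(s,\mu)|}\,d\mu\,ds\le Cl\ln\frac1t.
\end{equation*}
\end{lem}

\begin{proof}
First we check that $|a_l|\ge l^{-Cl}$. In the discrete case there is one path and $|\Delta_j|\le4$. In the case (Q2) all paths have the same product of weights, and Lemma \ref{lem paths} applies. In the case (Q1) a shortest path consists of $l$ steps $j\to j+1$ and one step $h\to h+n$, so the product of the weights is always $\widehat q(-n)$. By \eqref{Delta},
\begin{equation*}
0<\Delta_{0,j}=\Delta_{n,l-j}\le Cl^2,\qquad1\le j\le l.
\end{equation*}
Hence there is no cancellation in \eqref{a l}, and $|a_l|\ge|\widehat q(n)|(Cl^2)^{-l}\ge l^{-Cl}$.

By \eqref{cf}, $l\le K\le1/d_{2K}\le t^{-p}$. So Lemma \ref{lem leading} and Cauchy's inequality give a point $s_*$ with $|s_*|=t$ and
\begin{equation*}
|g(s_*,s_*)|\ge c\,l^{-Cl}t^N\ge t^{Cl}.
\end{equation*}
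On the other hand, $|g|\le1$ for $|s|\le2t$, $\mu\in D$. Apply Lemma \ref{lem mean} first to $g(s_*,\cdot)$ in $D$. Then apply it, for each real $\mu$, to $\zeta\mapsto g(t\zeta,\mu)$ in the disc $|\zeta|<2$, with $z=s_*/t$ and $\Gamma=[\frac12,1]$.
\end{proof}

\section{Passage through a resonance: hyperbolic case}\label{sec hyperbolic}

Call a closed rectangle $I\times I'$ of values of $(y,\mu)$ \emph{admissible} if $I$ satisfies \eqref{I} and $|v/v_0-1|\le\frac1{10}$ on $I\times I'$ for some constant $v_0\neq0$. The function $v$ is real analytic, and by Lemma \ref{lem twist} its zero set has measure zero. So for every $p$ countably many admissible rectangles cover almost all pairs $(y,\mu)$.

\begin{lem}\label{lem crossing}
Let the operator be non-degenerate and $I\times I'$ be admissible. There exists $C_0$ with the following property. Let $t\le1/C_0$, let $l,M\ge C_0$ be integers, and let
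\begin{equation}\label{crossing conditions}
y_l\in I,\qquad d_{8Ml}\ge t^p,\qquad t<\tau_{10Ml}.
\end{equation}
Put $J_l:=y_l+v_0t^2[\frac13,\frac23]$. Then for all $(y,\mu)\in J_l\times I'$ outside a set of measure at most $C_0t^2/M$ there exists $n\in\mathbb N$ such that, at $\lambda=\lambda(y,\mu)$,
\begin{equation}\label{growth}
t/4\le\tau(n)\le t,\qquad\|T(n)\|\ge\exp(n^{1/3}).
\end{equation}
\end{lem}

\begin{proof}
Use item 2 of Lemma \ref{lem normal} with $K=4Ml$. By \eqref{tongue}, for $\mu\in I'$ the image of $[t/2,t]$ under $\widetilde y(\cdot,\mu)$ contains $J_l$, and $|\partial_s\widetilde y|\le Ct$ on this interval. By Lemma \ref{lem width} and Chebyshev's inequality, the set of $(s,\mu)\in[t/2,t]\times I'$ with $|g|<t^{Ml}$ has measure at most $Ct/M$. Its image under $(s,\mu)\mapsto(\widetilde y,\mu)$ has measure at most $Ct^2/M$. For every other point $(y,\mu)\in J_l\times I'$ there exists $s\in[t/2,t]$ with
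\begin{equation*}
\widetilde y(s,\mu)=y,\qquad t^{Ml}\le|g(s,\mu)|\le t.
\end{equation*}

Fix this $s$ and take $X$ with $\tau(X)=s$. By \eqref{tau l}, $X\ge t^{-10Ml}\ge|g|^{-10}$. Let $n':=\lceil X\rceil$ and $n'':=n'+\lfloor\sqrt X\rfloor$. By \eqref{slow}, on $[n',n'']$ one has $|\tau-s|\le2X^{-1/2}\le2|g|^5$. By \eqref{tail}, $\|Z_1\|\le t^{2Ml}\le|g|^2$. Put $W_n:=B_0\widetilde B(s,\theta_n)\Lambda(y_l)^n$. These matrices and their inverses are uniformly bounded. From \eqref{freeze}, \eqref{normal 2} and \eqref{covariance},
\begin{equation*}
W_{n+1}^{-1}T(n+1,n)W_n=e^{Z_0(s,\delta)}+O(|g|^2),\qquad n'\le n<n''.
\end{equation*}

The matrix $Z_0(s,\delta)$ is Hermitian, does not depend on $n$, and has the eigenvalues $\pm|g|$. In its eigenbasis each of these factors preserves the cone $|u_2|\le|u_1|$ and on this cone multiplies $|u_1|$ by at least $e^{|g|/2}$, because $|g|$ is small. Since $|g|\ge X^{-1/10}$,
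\begin{equation*}
\|T(n'')\|\,\|T(n')\|\ge\|T(n'',n')\|\ge c\exp(X^{2/5}/3).
\end{equation*}
As $X$ is large and $n''\le2X$, either $n'$ or $n''$ satisfies \eqref{growth}.
\end{proof}

\section{Proof of the main results}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
\textit{1.} For $M\in\mathbb N$ let $\psi(j):=M\tau^2_{\lceil j/10\rceil}$. Since $d_j\le d_{\lceil j/10\rceil}$, we have $\sum\min\{\psi(j),d_j\}\le10M\mathfrak S<\infty$. By Proposition \ref{prop FK} and the remark after it, applied to $y$ and $-y$, almost every $y$ satisfies the conditions of Lemma \ref{lem bounded}. It remains to use fact (a) of Section \ref{sec prelim}.

\textit{2.} Let $p=2$, let $I\times I'$ be admissible and $C_1\in\mathbb N$. Denote by $\mathcal Z$ the closed set of $(y,\mu)\in(\nu,\nu+1)\times I'$ such that $\|T(n)\|\le C_1n^3$ for all $n\ge1$. Let $\Phi(y)$ be the measure of its section over $y$. By Lemma \ref{lem Green} and Fubini's theorem it suffices to prove that $\Phi=0$ a.e. on $I$.

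Fix an integer $M\ge C_0$ and define $t_l>0$ by
\begin{equation*}
t_l^2:=\tfrac14\min\{\tau_{10Ml}^2,d_{10Ml}\}.
\end{equation*}
The terms of $\mathfrak S$ are monotone, so $\sum t_l^2=\infty$. Also $t_l^2\le d_l$. By Proposition \ref{prop FK}, for a.e. $y\in I$ there are infinitely many $l$ with $y_l\in I$ and $|y-y_l|<t_l^2$. For these $l$ the conditions \eqref{crossing conditions} hold with $t=t_l$. If $l$ is large, then $n$ in \eqref{growth} is large, and so \eqref{growth} is impossible on $\mathcal Z$. Hence Lemma \ref{lem crossing} gives
\begin{equation*}
\frac1{|J_l|}\int_{J_l}\Phi\le\frac{3C_0}{|v_0|M}.
\end{equation*}
The interval $J_l$ has length $|v_0|t_l^2/3$ and lies within the distance $Ct_l^2$ from $y$. If $y$ is a Lebesgue point of $\Phi$, it follows that $\Phi(y)\le3C_0/(|v_0|M)$. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm log}]
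The amplitude satisfies \eqref{gamma}. The equality $\ln x_l=l\ln(1/\tau_l)$ gives $\ln x_l\sim\beta l\ln l$, so
\begin{equation}\label{tau log}
\tau_l\asymp(l\ln l)^{-\beta}.
\end{equation}

\textit{1.} For $\beta>\frac12$ already $\sum\tau_l^2$ converges. By \eqref{cf}, the terms of $\mathfrak S$ with $Q_k/2\le l<Q_k$ contribute at least $c$ if $\beta<\frac12$, and at least $c/\ln Q_k$ if $\beta=\frac12$. Each $l$ belongs to at most two such blocks, because $Q_{k+2}\ge2Q_k$. For a.e. $\omega$ one has $\ln Q_k=O(k)$. Finally, for $\beta=\frac12$ the terms with $Q_{k-1}\le l<Q_k$ contribute at most
\begin{equation*}
\sum_{l\le Q_k/\ln Q_k}\frac1{Q_k}+\sum_{Q_k/\ln Q_k<l<Q_k}\frac C{l\ln l}\le C\frac{\ln\ln Q_k}{\ln Q_k}.
\end{equation*}

\textit{2.} We use only the following properties of $\omega$, valid for large $l$ and $k$:
\begin{itemize}
\item[(i)] $d_l\ge l^{-C}$;
\item[(ii)] $Q_k$ grows at least exponentially and $Q_{k+1}\le Q_k^C$;
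\item[(iii)] for some $\varkappa>2\beta$ the points $l\omega$, $Q_k\le l<2Q_k$, cut $\mathbb R/\mathbb Z$ into arcs of length at most $2Q_k^{-\varkappa}$.
\end{itemize}
Property (iii) holds with $\varkappa=1$, since $\omega$ differs from its convergent by less than $Q_k^{-2}$.

Fix $\varepsilon>0$ with $1+\varepsilon<\varkappa/(2\beta)$. Let $Q=Q_k$, $M:=\lceil Q^\varepsilon\rceil$ and $Q\le l<2Q$. By (i), $d_{8Ml}\ge Q^{-C_1}$ with some $C_1$. Fix an integer $p\ge2$ with $p>2C_1/\varkappa$ and an admissible rectangle $I\times I'$. Define $t$ by $|v_0|t^2/3=2Q^{-\varkappa}$. By \eqref{tau log} and the choice of $\varepsilon$ and $p$, for large $k$ the conditions \eqref{crossing conditions} hold whenever $y_l\in I$.

By (iii) the intervals $J_l$ cover $I$, apart from neighbourhoods of its ends of length $O(t^2)$. Choose a subfamily with the same union which covers each point at most twice. It has at most $Ct^{-2}$ members, so the union of the exceptional sets of Lemma \ref{lem crossing} has measure at most $CQ_k^{-\varepsilon}$. This is summable in $k$. Thus for a.e. $(y,\mu)$ and all large $k$ there exist integers $m_k$ with
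\begin{equation*}
\|T(m_k)\|\ge\exp(m_k^{1/3}),\qquad\ln m_k\asymp t^{-1/\beta}\asymp Q_k^{\varkappa/(2\beta)}.
\end{equation*}

By (ii), $\ln m_{k+1}\le(\ln m_k)^C$. Given a large $m$, take the largest $k$ with $m_k<m$. Then $\ln m_k\ge(\ln m)^{c}$, and Lemma \ref{lem Green} gives
\begin{equation*}
\|\vec\chi(m)\|\le Cm^3\exp\bigl(-\exp\bigl(\tfrac13(\ln m)^c\bigr)\bigr).
\end{equation*}
So for a.e. $\mu$ and a.e. $\lambda\in\Sigma$ there is a solution $\chi$ which decays faster than every power. By (b), for a.e. $\alpha$ the remaining points of $\Sigma$ have zero spectral measure. A polynomially bounded solution has zero Wronskian with $\chi$ and hence is proportional to it. By (c), the spectral measure on $\Sigma$ is concentrated on eigenvalues with such eigenfunctions. Outside $\Sigma$ the spectrum is discrete.

\textit{3.} There is no absolutely continuous spectrum by item 1 and Theorem \ref{thm main}. In view of (b) it suffices to show that for a.e. $y$ no non-zero solution is square summable. Almost every $y$ satisfies $y+j\omega\notin\mathbb Z$ for all $j$ and, by the Borel--Cantelli lemma, $\nt{Q_ky}\ge1/Q_k$ for large $k$.

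Let $Q=Q_k$ be large and $Q':=Q_{k+1}\ge\exp(Q^{3/\beta})$. For $|j|\le Q'/(2Q)$ we have
\begin{equation*}
\nt{y+j\omega}\ge\frac{\nt{Qy}-|j|\nt{Q\omega}}Q\ge\frac1{2Q^2}.
\end{equation*}
Let $t=2^{-m}\in[(Q')^{-\beta/2},Q^{-2}]$ and $K:=\lceil t^{-1/\beta}\rceil$. Then $K\le Q'/(2Q)$ and $M_0t^2\le1/(2Q^2)$. Also $n_{m+1}\le\exp(Ct^{-1/\beta})\le t^{1-K/2}$. So Lemma \ref{lem level} applies on $[n_m,n_{m+1}]$ for all these $m$. It gives $\|T(n,N_1)\|\le C$ for $N_1\le n\le N_2$, where
\begin{equation*}
N_1\le\exp(CQ^{2/\beta})=o\bigl(\sqrt{Q'}\bigr),\qquad N_2\ge\exp\bigl(c\sqrt{Q'}\bigr).
\end{equation*}
Since $\|T(N_1)\|\le e^{CN_1}$, every non-zero solution satisfies
\begin{equation*}
\sum_n\|\vec u(n)\|^2\ge c(N_2-N_1)e^{-CN_1}.
\end{equation*}
The right-hand side tends to infinity along our sequence of $k$. As the potential is bounded, $u$ is not square summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm several}]
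Let $\omega,\delta,\theta\in\mathbb R^r$, $j\in\mathbb Z^r$ and $l\in\mathbb N^r$. Read $j\omega$ and $j\theta$ as scalar products, put $|j|:=\sum|j_i|$, and replace $l$ by $|l|$ wherever it measures size. Then Sections \ref{sec reduction}--\ref{sec elliptic} hold without other changes. If $\beta>\frac r2$, then $\sum_{j}\tau^2_{\lceil|j|/10\rceil}<\infty$ by \eqref{tau log}. So a.e. $y$ satisfies \eqref{nonres} by the Borel--Cantelli lemma, and Lemma \ref{lem bounded} gives the first assertion.

In Section \ref{sec width} the steps $j_i\to j_i\pm1$ now have weights $c_i$. In Lemma \ref{lem twist} each frequency contributes two terms, and exactly one term has a pole at $y=\omega_1$. The proof of Lemma \ref{lem leading} is unchanged. Under (Q1), $N=|l|+1$, and all shortest paths have the product of weights $\widehat q(-n)\prod c_i^{l_i}$. Their intermediate vertices are $(0,j)$ and $(n,l-j)$ with $0\le j_i\le l_i$, $j\neq0$. At these vertices $0<\Delta\le C|l|^2$, because $\omega_i>0$. So Lemma \ref{lem width} holds for $K\ge|l|+1$, and Lemma \ref{lem crossing} follows as before.

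It remains to check (i)--(iii) with $Q_k:=2^k$, $l\in[Q_k,2Q_k)^r$ and $\varkappa\in(2\beta,r)$. For a.e. $\omega$ and every $\varepsilon>0$ the Borel--Cantelli lemma gives $\nt{j\omega}\ge c|j|^{-r-\varepsilon}$ for $j\neq0$, which implies (i). Property (ii) is clear. For (iii) we use the transference theorem \cite[Chapter V, Theorem VI]{Cassels}: if $H\ge1$ and $\nt{j\omega}\ge H^{-1}X^{-r}$ for $0<\max|j_i|<X$, then every point of $\mathbb R/\mathbb Z$ lies within $X^{-r}$ of some $j\omega$ with $\max|j_i|\le HX$. We may take $H=CX^\varepsilon$ and $X=Q_k^{\varkappa/r}$. For small $\varepsilon$ and large $k$ one has $HX<Q_k/3$. Translating the cube of indices into $[Q_k,2Q_k)^r$ only rotates these points, so (iii) holds. The proof of item 2 of Theorem \ref{thm log} now applies.
\end{proof}

\end{document}
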